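\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\be}{\bar\eta}
\newcommand{\one}{\mathbf 1}

\title[The threshold for weakly collisional Landau damping]{The sharp threshold for nonlinear Landau damping in a weakly collisional regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nonlinear Vlasov--Poisson equation on the torus near a Maxwellian, with linear Boltzmann or Fokker--Planck collisions of small frequency $\nu$. From high Sobolev regularity up to Gevrey~3, we determine within a constant factor the size of the perturbations for which Landau damping holds uniformly in $\nu$. For Fokker--Planck collisions this size is $\nu^{1/3}\log^2(1/\nu)$ in Sobolev spaces and $\nu^{(1-3s)/(3-3s)}$ in the Gevrey class $1/s$, $0<s<1/3$. For linear Boltzmann collisions it is $\nu\log^2(1/\nu)$ and $\nu^{(1-3s)/(1-s)}$.
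\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a hot plasma, collisions are rare and the electric field is damped mainly by phase mixing. Tristani~\cite{T} proved that, for the linearized Vlasov--Poisson equation with Sobolev data, this damping is uniform as the collision frequency tends to zero. In the nonlinear equation it competes with plasma echoes, which can rebuild the field long after it has decayed. Echoes are held back by the regularity of the perturbation, by its smallness, and eventually by collisions. Our aim is to find the exact balance between these three effects for the two collision operators of~\cite{T}.

\subsection{The model}
Let $M(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$ and $\T^d=\R^d/(2\pi\mathbb Z)^d$. We write the distribution function as $f=M+h$, with $h$ real and of mean zero on $\T^d\times\R^d$, and consider
\begin{equation}\label{eq}
\left\{\begin{aligned}
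&\partial_th+v\cdot\nabla_xh+E\cdot\nabla_v(M+h)=\nu\,\CC(h),\qquad h|_{t=0}=h_{in},\\
&E=-\nabla_x(-\Delta_x)^{-1}\rho,\qquad \rho=\textstyle\int_{\R^d}h\,dv .
\end{aligned}\right.
\end{equation}
The collision frequency $\nu$ is called $\eps$ in~\cite{T}; we keep the letter $\eps$ for amplitudes. The operator $\CC$ is one of the following, and $T$ is the time after which it destroys spatial inhomogeneities:
\begin{align*}
&\text{linear Boltzmann:}&&\CC(h)=\rho M-h,&&T:=\nu^{-1},\\
&\text{Fokker--Planck:}&&\CC(h)=\Delta_vh+\operatorname{div}_v(vh),&&T:=\nu^{-1/3}.
\end{align*}

\subsection{Main results and known results}
\subsubsection*{Main results and comments}
Fix integers $\ell>d/2$ and $\sigma\ge d+14$, and a number $W\geq1$. Regularity is measured by a function $w:[1,\infty)\to[1,\infty)$ such that
\begin{equation}\label{w}
w\text{ is nondecreasing},\quad r^{-1/3}w(r)\text{ is nonincreasing},\quad w(r)\ge\log r,\quad w(1)\le W,
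\end{equation}
through the norm
\[
\|h\|_w^2:=\sum_{|\alpha|\le\ell}\sum_{k\in\mathbb Z^d}\int_{\R^d}\la k,\xi\ra^{2\sigma}e^{2w(\la k,\xi\ra)}|\partial_\xi^\alpha\widehat h(k,\xi)|^2\,d\xi .
\]
The function $N\mapsto w(NT)/N$ is continuous and strictly decreasing to $0$. We can therefore define $N_*\ge1$ and $\eps_*$ by
\begin{equation}\label{star}
N_*=w(N_*T),\qquad \eps_*:=\frac{N_*^2}{T}=\frac{w(N_*T)^3}{N_*T}\le W^3 .
\end{equation}

\begin{theo}\label{main}
For either collision operator, there exist $\nu_0,\delta,c,C>0$, depending only on $d,\ell,\sigma,W$, such that the following holds for $0<\nu\le\nu_0$.

\emph{(i)} If $h_{in}$ has mean zero and $\|h_{in}\|_w\le\eps\le\delta\eps_*$, then the solution of~\eqref{eq} is global and
\begin{equation}\label{damp}
\forall\,t\ge0,\qquad\|\rho(t)\|_{L^2_x}\le C\eps\,\la t\ra^{1-\sigma}e^{-w(\la t\ra)/3}\,e^{-t/(8T)} .
\end{equation}

\emph{(ii)} If $\eps_*\le c$, there exist a mean-zero datum with $M+h_{in}\ge0$ and $\|h_{in}\|_w\le C\eps_*$, and a time $t\in[cT,T]$, such that
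\[
\|\rho(t)\|_{L^2_x}\ge T^{-10}.
\]
\end{theo}

At the time given by (ii), estimate~\eqref{damp} would give $O(T^{1-\sigma})$. Hence (i) fails for large $\delta$, whatever the constant in~\eqref{damp} and even without its exponential factors. The condition $\eps_*\le c$ holds for small $\nu$ as soon as $w(r)=o(r^{1/3})$.

The weight $w(r)=3+\log r$ gives the Sobolev space $H^{\sigma+1}$ with velocity weight $\la v\ra^\ell$. The weight $w(r)=3+\log r+\lambda r^s$, with $\lambda>0$ and $0<s\le1/3$, gives the Gevrey class $1/s$. As $\nu\to0$, the threshold $\eps_*$ has the following order.
\[
\begin{array}{l|cc}
&\text{Fokker--Planck}&\text{linear Boltzmann}\\ \hline
\text{Sobolev}&\nu^{1/3}\log^2(1/\nu)&\nu\log^2(1/\nu)\\[2pt]
\text{Gevrey, }s<1/3&\lambda^{\frac2{1-s}}\,\nu^{\frac{1-3s}{3-3s}}&\lambda^{\frac2{1-s}}\,\nu^{\frac{1-3s}{1-s}}\\[2pt]
\text{Gevrey, }s=1/3&\lambda^3&\lambda^3
\end{array}
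\]
In the last line, (ii) applies when $\lambda$ is small.

\begin{rem}
We do not treat the Landau operator or the nonlinear Fokker--Planck operator. The data in \emph{(ii)} decay only polynomially in $v$. The exponent $10$ and the lower bound on $\sigma$ are not optimized; in particular we ask for more regularity than the linear theorem of~\cite{T}.
\end{rem}

\subsubsection*{Strategy of the proof}
Heuristically, a background of size $\eps$ turns a density mode $k+1$ of velocity frequency $\eta$ into a mode $k$, at time $\eta/k$, with a gain $\eps\eta/k^3$. Collisions erase the background after time $T$, so the total gain is $\exp(C\min\{(\eps\eta)^{1/3},(\eps T)^{1/2}\})$. The number $\eps_*$ is the largest $\eps$ for which this minimum stays below $w(\eta)$ for all $\eta$. For (i), we build exactly this loss into a time-dependent Fourier weight.

For (ii), there is an obstacle in the Fokker--Planck case. A mode $k=N$ with $\eta\approx NT$ is damped by $e^{-cN^2}$ before its first echo, while the whole cascade gains only $e^{CN}$. We get around this with a background containing all spatial harmonics. We start from the mode $N^2$, which resonates early, and descend to modes of order $N$ by long jumps, at a small cost. The same harmonics then allow a single wave packet to grow at nearly the largest rate that is possible at any frequency. For this reason the nonlinear terms can be controlled without frequency localization or higher-order expansions.

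\subsubsection*{State of the art}
For $\nu=0$, nonlinear damping is due to Mouhot and Villani~\cite{MV}. It was extended to Gevrey classes $s>1/3$ in~\cite{BMM,GNR} and to $s=1/3$ in~\cite{IPWW}. Echo cascades were constructed in~\cite{B2,Z}.

For $\nu>0$, Bedrossian~\cite{B1} proved damping for Sobolev data of size $\nu^{1/3}$, with nonlinear Fokker--Planck collisions, and conjectured that this is sharp up to logarithms. Chaturvedi, Luk and Nguyen~\cite{CLN} reached the same size for the Landau operator; see~\cite{BZZ2} for Gevrey data. The Gevrey exponent $\frac{1-3s}{3-3s}$ was shown to be sufficient by Luo~\cite{L1}, for~\eqref{eq} with Fokker--Planck collisions and including $s=1/3$. It was obtained independently, up to an arbitrarily small loss in $s$, by Bedrossian, Zhao and Zi~\cite{BZZ} for the nonlinear operator. The Gevrey Fokker--Planck case of (i) is therefore not new. At low regularity the threshold is different~\cite{ZZ1}.

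In the opposite direction, Zhao and Zi~\cite{ZZ2} obtained norm inflation for the Landau operator at size $\nu^{1/3}\log^p(1/\nu)$, with $p$ larger than the Sobolev index. The closest work to ours is by Luo~\cite{L2}. For~\eqref{eq} with Fokker--Planck collisions, it gives norm inflation at size $\nu^{1/3}\log^{7/3}(1/\nu)$ in Sobolev spaces and $\nu^{(1-3s)/(3-2s)}$ in Gevrey classes, and it points out the remaining gap with~\cite{L1}. Theorem~\ref{main} closes the Gevrey gap, and closes the Sobolev gap by moving both of its ends. It also detects the instability in the $L^2$ norm of the density. The nonlinear problem with linear Boltzmann collisions is considered in~\cite{Ma}, but we know of no earlier threshold result for it.

Several of our tools are borrowed. The change of variables below and the use of a ghost multiplier come from~\cite{B1}. The splitting of the nonlinear terms follows~\cite{BMM}, the use of the resolvent follows~\cite{GNR,L1}, and weights with a frequency-dependent decay time appear in~\cite{IPWW}. The size of the total echo gain was predicted in~\cite{BZZ}. Backgrounds without electric field are used in~\cite{Z,L2}, and the homogeneous tail which ensures positivity is taken from~\cite{L2}. Our last step is a variant of the classical passage from linear to nonlinear instability~\cite{GS}.

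\subsection{Notations and tools}
We set $\widehat h(k,\xi)=(2\pi)^{-d}\int he^{-ik\cdot x-i\xi\cdot v}dx\,dv$, $\rho_k(t)=\widehat h(t,k,0)$ and $\widehat M(\xi)=e^{-|\xi|^2/2}$. Note that $\rho_0=0$. We write $\la k,\xi\ra=(1+|k|^2+|\xi|^2)^{1/2}$. Constants, including those in $\ls$, depend only on $d,\ell,\sigma,W$, and $\nu$ is always assumed small.

We use the classical local theory in Sobolev spaces $H^n$, $n>d/2+2$, with a weight $\la v\ra^{j}$, $j>d/2$. There is a unique local solution, it can be continued as long as its norm is finite, and it keeps any additional Sobolev regularity of the datum.

\subsubsection*{The profile}
Put $(\nu_1,\nu_2)=(\nu,0)$ for Fokker--Planck collisions and $(\nu_1,\nu_2)=(0,\nu)$ for linear Boltzmann collisions. Define
\[
\chi(t)=\int_0^te^{-\nu_1s}ds,\qquad\be=e^{\nu_1t}(\eta-k\chi(t)),\qquad g(t,k,\eta)=\widehat h(t,k,\be).
\]
Then $\rho_k(t)=g(t,k,k\chi(t))$ and
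\begin{equation}\label{g}
\partial_tg+(\nu_1|\be|^2+\nu_2)g=\Big(\nu_2-\frac{k\cdot\be}{|k|^2}\Big)\rho_k\widehat M(\be)-\sum_{l\ne0}\frac{l\cdot\be}{|l|^2}\,\rho_l\,g(t,k-l,\eta-l\chi(t)),
\end{equation}
where the first term on the right is absent for $k=0$. The points $(k,\eta)$ and $(k-l,\eta-l\chi(t))$ have the same $\be$. Let
\[
S(t,s;k,\eta)=\exp\Big(-\int_s^t(\nu_1|\be|^2+\nu_2)\Big),\qquad S_k(t)=\exp\Big(-\nu_2t-\nu_1|k|^2\int_0^t\chi^2\Big).
\]
For $\eta=k\chi(t)$ we have $\be(s)=k\chi(t-s)$ and $S=S_k(t-s)$. Duhamel's formula and the identity $\chi^2/2+\nu_1\int_0^t\chi^2=\int_0^t\chi$ then give, for $k\neq0$,
\begin{equation}\label{volt}
\rho_k=H_k+K_k*\rho_k,\qquad K_k(t)=(\nu_2-\chi(t))\exp\Big(-\nu_2t-|k|^2\int_0^t\chi\Big),
\end{equation}
where $*$ is the convolution on $\R_+$ and
\begin{multline}\label{H}
H_k(t)=S_k(t)\widehat{h_{in}}(k,k\chi(t))\\-\sum_{l\neq0}\int_0^t\frac{k\cdot l}{|l|^2}\chi(t-s)S_k(t-s)\rho_l(s)\,g(s,k-l,k\chi(t)-l\chi(s))\,ds .
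\end{multline}

\subsubsection*{Elementary lemma}
\begin{lem}\label{S}
For $k\ne0$ and $s\le t$, we have $S(t,s;k,\eta)\le e^4e^{-(t-s)/T}$.
\end{lem}
\begin{proof}
Only the Fokker--Planck case needs a proof. The quantity $y=\be\cdot k/|k|$ solves $y'=\nu y-|k|$. It is thus monotone, with speed at least $1/2$ while $|y|\le T$. So $|\be|\le T$ during a time at most $4T$, and $\nu\int_s^t|\be|^2\ge\nu T^2(t-s-4T)=(t-s)/T-4$.
\end{proof}

\subsection{Outline of the paper}
Part (i) of Theorem~\ref{main} is proved in Section~\ref{sec2} and part (ii) in Section~\ref{sec3}. Both sections handle the two operators together.

\section{Damping below the threshold}\label{sec2}

Set $\mu=1/(4T)$ and $t_0=1/\nu_1\in(0,\infty]$. On $[0,t_0]$ we have $t/2\le\chi(t)\le t$ and $e^{\nu_1t}\le e$. The result of this section also describes the distribution function.

\begin{theo}\label{stab}
Under the assumptions of Theorem~\ref{main}\,\emph{(i)}, estimate~\eqref{damp} holds. Moreover, for $t\ge0$, $k\ne0$ and $\xi\in\R^d$,
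\begin{equation}\label{hdec}
|\widehat h(t,0,\xi)|\ls\eps e^{-\nu t/2},\qquad|\widehat h(t,k,\xi)|\ls\eps\,\frac{\la\xi\ra^{\sigma-5}}{\la t\ra^{\sigma-5}}\,e^{-t/(8T)},
\end{equation}
and for $t\le t_0$,
\begin{equation}\label{prof}
\sum_{|\alpha|\le\ell}\sum_k\int\la k,\eta\ra^{2(\sigma-4)}e^{w(\la k,\eta\ra)}|\partial_\eta^\alpha g(t,k,\eta)|^2d\eta\ls\eps^2 .
\end{equation}
\end{theo}

\subsection{The Penrose criterion}
\begin{lem}\label{res}
There exists $\lambda_0>0$ such that the solution of~\eqref{volt} is $\rho_k=H_k+G_k*H_k$, with $\int_0^\infty e^{\lambda_0|k|t}|G_k(t)|\,dt\ls1$ uniformly in $k\neq0$ and in small $\nu$.
\end{lem}
\begin{proof}
Since $\chi$ is concave, $\int_0^t\chi\ge\frac14t\min(t,t_0)$. With $x=|k|t$ and $\nu\le1/12$, this gives $|k|^2\int_0^t\chi\ge\frac14x\min(x,12)\ge2x-4$. Hence $|K_k(t)|\ls(\nu+t)e^{-2|k|t}$, and the norm of $K_k$ in the convolution algebra $L^1(e^{|k|t}dt)$ is $O(1/|k|)$. A Neumann series settles all but finitely many $k$.

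For each remaining $k$, dominated convergence shows that $K_k\to K_k^0:=-te^{-|k|^2t^2/2}$ in this algebra as $\nu\to0$. The Maxwellian satisfies the Penrose condition: $1-\int_0^\infty K_k^0(t)e^{-zt}dt\ne0$ for $\operatorname{Re}z\ge0$ (see~\cite{MV,T}). This function of $z$ is entire and tends to $1$ at infinity in $\operatorname{Re}z\ge-|k|$. It therefore has no zero in $\operatorname{Re}z\ge-\lambda_0|k|$ for some $\lambda_0\in(0,1]$. By the Paley--Wiener theorem~\cite[Ch.~2]{GLS}, $1-K_k^0*$ is invertible in the algebra $L^1(e^{\lambda_0|k|t}dt)$ with a unit adjoined. Invertibility is stable under small perturbations, which concludes the proof.
\end{proof}

\subsection{The weight}
Let $B\ge1$ be a large constant to be fixed later. Implicit constants will not depend on it. With $\eps_t=\eps e^{-\mu t}$, define
\begin{gather*}
\gamma(t,r)=B\min\Big\{\Big(\frac{\eps_t}{t}\Big)^{1/2},\Big(\frac{r^2\eps_t}{t^5}\Big)^{1/4}\Big\},\\
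\Lambda(t,r)=\Big(\frac12+\frac1{4(1+t)}\Big)w(r)+\int_t^\infty\gamma(s,r)\,ds,\qquad A_p(t,r)=r^pe^{\Lambda(t,r)} .
\end{gather*}
We also write $A_p(t,k,\eta)$ for $A_p(t,\la k,\eta\ra)$, and we often omit $t$.

\begin{lem}\label{weight}
If $24B\delta^{1/3}\le1$, then $w/2\le\Lambda\le w$. Moreover, for $0\le p\le\sigma$ and $r,r_1,r_2\geq1$,
\begin{align}
&A_p(r)\ls A_p(\max(r_1,r_2))\,A_0(\min(r_1,r_2))&&\text{if }r\le r_1+r_2,\label{prod}\\
&|A_p(r)-A_p(r_2)|\ls w(r_2)\,\frac{r_1}{r_2}\,A_0(r_1)A_p(r_2)&&\text{if }|r-r_2|\le r_1\le r_2/2.\label{comm}
\end{align}
\end{lem}
\begin{proof}
Splitting the integral at $t=r^{2/3}\eps^{-1/3}$ gives $\int_0^\infty\gamma\,dt\le6B(\eps r)^{1/3}$. Using only the first term in the minimum gives $\int_0^\infty\gamma\,dt\le6B(\eps T)^{1/2}$. Let $r_*=N_*T$. By~\eqref{w} and~\eqref{star}, we have $(\eps_*r)^{1/3}=w(r_*)(r/r_*)^{1/3}\le w(r)$ for $r\le r_*$, and $(\eps_*T)^{1/2}=w(r_*)\le w(r)$ for $r\ge r_*$. Thus $\int_0^\infty\gamma\,dt\le6B\delta^{1/3}w\le w/4$.

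In the variable $r$, the function $\Lambda$ is nondecreasing and $\Lambda/r$ is nonincreasing. So $\Lambda$ is subadditive, which gives~\eqref{prod}. For $x\le x'$ we also get $\log A_p(x')-\log A_p(x)\le(p+w(x))(x'-x)/x$. Together with~\eqref{prod}, this gives~\eqref{comm}.
\end{proof}

By~\eqref{prod}, $A_p$ varies by a bounded factor on unit balls. The Sobolev embedding therefore yields
\begin{equation}\label{sob}
A_p(k,\eta)^2|g(k,\eta)|^2\ls\sum_{|\alpha|\le\ell}\int_{|\eta'-\eta|\le1}A_p(k,\eta')^2|\partial^\alpha_\eta g(k,\eta')|^2d\eta' .
\end{equation}

The estimates below are a priori estimates. To make every quantity finite and continuous in time, one first smooths $h_{in}$ and replaces $w$ by $\min(w,R)$ with $R\ge1+24B(\eps T)^{1/2}$. Lemma~\ref{weight} remains true, and no constant depends on $R$ or on the smoothing.

\subsection{From the density to the distribution function}
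Fix a finite $t_1\le t_0$ and set
\begin{gather*}
X_k=\sup_{t\le t_1}e^{\mu t}A_{\sigma-1}(t,k,k\chi(t))|\rho_k(t)|,\qquad X=\|(X_k)\|_{\ell^2},\\
Z=\sup_{t\le t_1,\,k,\,\eta}e^{\mu t\one_{k\ne0}}A_{\sigma-5}(t,k,\eta)|g(t,k,\eta)| .
\end{gather*}
The linear Boltzmann gain term requires the multiplier
\[
\mm(t,k,\eta)=\exp\Big(-C_1\nu_2\one_{k\ne0}\int_0^t\la\eta-ks\ra^{-2}ds\Big),
\]
where $C_1$ is a large constant. The integral is at most $\pi/|k|$, so $1/2\le\mm\le1$ for small $\nu$. Distinguishing $|\be|\le2|k|t$ from $|\be|>2|k|t$, we also find
\begin{equation}\label{m}
(1-\mm)|\be|\ls t .
\end{equation}
Write $g^\alpha=\partial_\eta^\alpha g$ and $\EE_p=\sum_{|\alpha|\le\ell}\sum_k\int\mm^2A_p^2|g^\alpha|^2d\eta$.

\begin{lem}\label{kin}
If $X$ is small enough, then on $[0,t_1]$,
\[
\EE_{\sigma-4}^{1/2}\ls\eps+X,\qquad\EE_\sigma^{1/2}\ls(\eps+X)\la t\ra^3,\qquad Z\ls\eps+X .
\]
\end{lem}
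\begin{proof}
Let $p\in\{\sigma-4,\sigma\}$. Up to constant factors, differentiating $\EE_p$ produces the dissipation terms
\begin{gather*}
I_1=\la t\ra^{-2}\sum\int wA_p^2|g^\alpha|^2,\qquad I_2=\nu_1\sum\int|\be|^2A_p^2|g^\alpha|^2,\\ I_3=C_1\nu_2\sum_{k\ne0}\sum_\alpha\int\la\be\ra^{-2}A_p^2|g^\alpha|^2 .
\end{gather*}

\emph{Linear terms.} The commutator of $\partial_\eta^\alpha$ with $\nu_1|\be|^2$ contributes at most a small fraction of $I_2$ plus $C\nu_1\EE_p$. By~\eqref{prod}, $A_p(k,\eta)\ls A_p(k,k\chi)A_p(\la\be\ra)$, and the last factor is absorbed by the Gaussian $\widehat M(\be)$. The term containing $k\cdot\be/|k|^2$ thus contributes at most
\[
C\big\||k|^{-1}A_p(k,k\chi)\rho_k\big\|_{\ell^2}\EE_p^{1/2}\ls\la t\ra^{p-\sigma+1}X\EE_p^{1/2}.
\]
The term $\nu_2\rho_k\widehat M(\be)$ contributes at most
\[
C\nu_2\sum_{k\ne0}\sum_\alpha A_p(k,k\chi)|\rho_k|\,\|\la\be\ra^{-1}A_pg^\alpha(k,\cdot)\|_{L^2}.
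\]
By~\eqref{sob} at $\eta=k\chi$, this is $\ls I_3/C_1$. It is absorbed once $C_1$ is large.

\emph{Nonlinear terms.} Put $r=\la k,\eta\ra$, $r_1=\la l,l\chi\ra$ and $r_2=\la k-l,\eta-l\chi\ra$. Then $|r-r_2|\le r_1$, $r_1\approx|l|\la t\ra$ and $|\be|\ls\la t\ra r_2$. Since $\rho_{-l}=\overline{\rho_l}$, the transport operator in~\eqref{g} is skew-adjoint. So only its commutators with $\mm A_p$ and with $\partial_\eta^\alpha$ contribute. Their total is bounded by a constant times
\[
\sum_{|\alpha|,|\alpha'|\le\ell}\sum_{k,l}\int A_p(r)|g^\alpha(k,\eta)|\;J\,\frac{|\rho_l|}{|l|}\,|g^{\alpha'}(k-l,\eta-l\chi)|\,d\eta,
\]
where, by~\eqref{m}, we can take $J=|\be|\,|A_p(r)-A_p(r_2)|+\la t\ra A_p(r_2)+A_p(r)$.

If $r_1\le r_2/2$, Lemma~\ref{weight} gives $J\ls\la t\ra A_1(r_1)\sqrt{w(r)w(r_2)}\,A_p(r_2)$. Since $\sum_lA_1(r_1)|\rho_l|\ls X\la t\ra^{2-\sigma}$, this region contributes at most $CXI_1$. It is absorbed when $X$ is small.

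If $r_1>r_2/2$, then $J\ls\la t\ra A_p(r_1)A_1(r_2)$. By Young's inequality, this region contributes at most a constant times
\[
\la t\ra\,\EE_p^{1/2}\,\big\||l|^{-1}A_p(r_1)\rho_l\big\|_{\ell^2}\sum_{\alpha',m}\|A_1g^{\alpha'}(m,\cdot)\|_{L^2}\ls\la t\ra^{p-\sigma+2}X\,\EE_{\sigma-4}^{1/2}\EE_p^{1/2}.
\]
Altogether,
\[
\frac d{dt}\EE_p\ls\nu_1\EE_p+\la t\ra^{p-\sigma+2}X(1+\EE_{\sigma-4}^{1/2})\EE_p^{1/2}.
\]
Since $\nu_1t\le1$ and $\EE_p(0)\ls\eps^2$, Gronwall's lemma gives the bound for $p=\sigma-4$, and then the bound for $p=\sigma$.

\emph{Pointwise bound.} By~\eqref{prod}, \eqref{sob} and the Cauchy--Schwarz inequality in $l$, the right-hand side of~\eqref{g} multiplied by $A_{\sigma-5}$ is $\ls e^{-\mu t}\la t\ra^{-3}X(1+\EE_{\sigma-4}^{1/2})$. The weight decreases in time. Duhamel's formula and Lemma~\ref{S} therefore give $Z\ls\eps+X$.
\end{proof}

\subsection{Proof of Theorem~\ref{stab}}
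We first work on $[0,t_0]$, which is the whole half-line for linear Boltzmann collisions.

\begin{proof}[Proof of the estimates for $t\le t_0$]
Let $\omega_k(t)=e^{\mu t}A_{\sigma-1}(t,k,k\chi(t))$. By~\eqref{prod} and $w(r)\le Wr^{1/3}$, we have $\omega_k(t)\ls e^{\lambda_0|k|(t-s)}\omega_k(s)$ for $s\le t$. Lemma~\ref{res} then gives $X_k\ls\sup_{t\le t_1}\omega_k|H_k|$. By Lemma~\ref{S} and~\eqref{sob}, the first term of~\eqref{H} contributes at most $C\eps$ to $X$. For the second term we now set
\begin{gather*}
m=k-l,\qquad\zeta=k\chi(t)-l\chi(s),\\ r=\la k,k\chi(t)\ra,\qquad r_1=\la l,l\chi(s)\ra,\qquad r_2=\la m,\zeta\ra,
\end{gather*}
and we use $e^{\mu t}S_k(t-s)\ls e^{\mu s}e^{-3\mu(t-s)}$.

\emph{The region $r_2\ge r_1$.} Here $|k|\chi(t-s)\le r$ and $A_\sigma(t,r)\ls A_\sigma(s,r_2)A_0(s,r_1)$. By~\eqref{sob} and Young's inequality, the contribution to $X$ is
\[
\ls\int_0^{t_1}\sum_le^{\mu s}A_0(s,r_1)|\rho_l(s)|\;\EE_\sigma(s)^{1/2}\,ds\ls X(\eps+X).
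\]

\emph{The region $r_2<r_1$.} Here $A_{\sigma-1}(t,r)\ls A_{\sigma-1}(s,r_1)A_0(s,r_2)\exp(-\int_s^t\gamma(\cdot,r))$. The contribution to $\omega_k|H_k|$ is thus $\ls Z\sum_lI_{kl}X_l$, where
\[
I_{kl}=\int_0^t\frac{|k|\chi(t-s)}{|l|}\,r_2^{5-\sigma}\,e^{-\mu s\one_{m\ne0}-3\mu(t-s)}\exp\Big(-\int_s^t\gamma(\cdot,r)\Big)ds .
\]
We claim that
\begin{equation}\label{echo}
\eps I_{kl}\ls(\eps+B^{-2})\la m\ra^{-d-1}.
\end{equation}
Since $k(\chi(t)-\chi(s))=\zeta-m\chi(s)$, we have $|k|\chi(t-s)\ls|\zeta|+|m|s$. We also have $\int_0^t\la\zeta\ra^{-2}ds\ls1/|l|$.

If $m=0$, or $s\le1$, or $|\zeta|\ge\chi(s)/2$, then $|k|\chi(t-s)\ls r_2^2$. This part of $I_{kl}$ is $\ls\la m\ra^{9-\sigma}$.

In the remaining case, $|k|(t-s)\ge\chi(s)/2\ge s/4$, so that $t-s\ge t/(5|k|)$. Put $\kappa=(\eps_tt)^{1/2}/|k|$. Since $\gamma$ decreases in time and $r\ge|k|t/2$,
\[
\int_s^t\gamma(\cdot,r)\ge\frac t{5|k|}\,\gamma(t,|k|t/2)\ge\frac B8\min(\kappa,\sqrt\kappa).
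\]
Using $|k|\chi(t-s)\ls tr_2$ and $|k|\ls|l|\la m\ra$, we bound this part of $\eps I_{kl}$ by
\[
C\la m\ra^{10-\sigma}\kappa^2e^{-B\min(\kappa,\sqrt\kappa)/8}\ls B^{-2}\la m\ra^{10-\sigma}.
\]
This proves~\eqref{echo}.

\emph{Conclusion.} By Young's inequality and Lemma~\ref{kin}, as long as $X$ is small,
\[
X\le C_2\eps+C_2X(\eps+X)+C_2\frac{\eps+X}{\eps}(\eps+B^{-2})X .
\]
We may assume that $X\le C_2\eps$ when $t_1=0$. Choose $B$ large and then $\delta$ small, recalling that $\eps\le\delta W^3$. Then $X\le4C_2\eps$ implies $X\le2C_2\eps$. By continuity, the solution exists on $[0,t_0]$ and $X\ls\eps$.

Since $\la k,k\chi(t)\ra\ge\la t\ra/2$ and $w(2r)\le2^{1/3}w(r)$, the bound on $X$ gives~\eqref{damp}. Lemma~\ref{kin} gives~\eqref{prof} and the second bound in~\eqref{hdec}. In the Fokker--Planck case, the first bound in~\eqref{hdec} follows from $Z\ls\eps$, because $\nu t\le1$. In the linear Boltzmann case, the right-hand side of~\eqref{g} for $k=0$ is $\ls XZe^{-2\mu t}\la t\ra^{-3}$ with $2\mu=\nu/2$, and we conclude by Duhamel's formula.
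\end{proof}

\begin{proof}[Proof of the estimates for $t\ge t_0$, in the Fokker--Planck case]
We take $t_0=1/\nu$ as the new origin of time and call $h_0$ the new datum. By the previous step,
\[
\sum_{k\ne0}\sup_\xi|\widehat{h_0}(k,\xi)|\le\eps_1:=C\eps e^{-\nu^{-2/3}/4}.
\]
Moreover, $\widehat{h_0}(0,\cdot)$ vanishes at $0$, is $O(\eps\la\xi\ra^{-3})$, and has $C^{1/2}$ norm $O(\eps)$ by~\eqref{prof}. Write $\widehat h(t,0,\xi)=h^L+h^N$, where
\[
h^L(t,\xi)=e^{-(1-e^{-2\nu t})|\xi|^2/2}\,\widehat{h_0}(0,e^{-\nu t}\xi),\qquad\text{so that}\qquad|h^L|\ls\eps e^{-\nu t/2}\la\xi\ra^{-3}.
\]
Diffusion absorbs the factor $\be$ in~\eqref{g}. Indeed, $\int_0^t\nu|\be|^2S\,ds\le1$. With the Cauchy--Schwarz inequality and Lemma~\ref{S}, this gives, for $k\ne0$,
\[
\int_0^t|\be|S\,e^{\mu(t-s)}ds\ls(T/\nu)^{1/2}\le\nu^{-1}.
\]
For $k=0$ we have $|\be|S\le(e^{2\nu(t-s)}-1)^{-1/2}$. For all $k$ we have $\int_0^t|\be|S\,ds\le(t/\nu)^{1/2}$. By contraction, Duhamel's formula can thus be solved uniquely, and the solution continued, as long as $\sum_k\sup_{t,\xi}|\widehat h|$ is finite. On an interval of existence, let
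\[
P=\sum_{k\ne0}\sup_te^{\mu t}|\rho_k|,\qquad U=\sum_{k\ne0}\sup_{t,\xi}e^{\mu t}|\widehat h(t,k,\xi)|,\qquad V=\sup_{t,\xi}e^{\nu t/2}|h^N| .
\]
We apply Duhamel's formula for $U$ and $V$, and Lemma~\ref{res} for $P$:
\[
U\ls\eps_1+\nu^{-1}P(1+U+V),\qquad V\ls\nu^{-1}PU,\qquad P\ls\eps_1+\eps P+\nu^{-1}P(U+V).
\]
The term $\eps P$ comes from $h^L$, because $\int_0^\infty\chi\la\chi\ra^{-3}e^{-3\mu t}dt\ls1$.

As long as $U+V\le\nu^2$, we obtain $P\ls\eps_1$, $U\ls\eps_1/\nu$ and $V\ls\eps_1^2/\nu^2$. These bounds are much smaller than $\nu^2$, so they hold for all times. In the original time variable, they give the first bound in~\eqref{hdec} and
\[
\sum_{k\ne0}\sup_\xi|\widehat h(t,k,\xi)|\ls\eps\nu^{-1}e^{-\mu t}.
\]
For $t\ge1/\nu$ we have $\mu t/2\ge t^{2/3}/8$. The factor $e^{-\mu t/2}$ therefore absorbs $\nu^{-1}\la t\ra^\sigma e^{w(\la t\ra)}$, and the remaining estimates follow.
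\end{proof}

\section{Echoes above the threshold}\label{sec3}

We now prove the following form of Theorem~\ref{main}\,(ii).

\begin{theo}\label{inst}
If $\eps_*\le c$, there is a mean-zero datum with $M+h_{in}\ge0$ and $\|h_{in}\|_w\le C\eps_*$ such that $|\rho_k(t)|\ge T^{-10}$ for some $k\ne0$ and some $t\in[cT,T]$. At that time, the left-hand side of~\eqref{prof} is at least $cT^2$.
\end{theo}

The last assertion follows from the first one by the Sobolev embedding at $\eta=k\chi(t)$, since $\sigma\ge15$. It suffices to treat $d=1$. Indeed, multiplying a one-dimensional solution by the Maxwellian in $(v_2,\dots,v_d)$ gives a solution in dimension $d$, and multiplies $\|h_{in}\|_w$ by at most a constant.

\subsection{The background and the initial datum}
Let $\theta\in(0,1/2)$ be a small absolute constant, fixed in Lemma~\ref{low}. Let $\Gamma$ be a large constant, and set
\begin{gather*}
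N=\lceil\Gamma N_*\rceil,\qquad T_1=\theta T,\qquad T_2=1.01\,T_1,\\ \eps=N^2/T_1,\qquad k_0=N^2,\qquad\eta_0=NT_1 .
\end{gather*}
We choose $c$ and $\nu_0$ after $\Gamma$, and implicit constants do not depend on $\Gamma$. Thus $\eps\le4\Gamma^2\eps_*/\theta$ is as small as we wish, and $\Gamma\log T\le N\le\sqrt T$.

We use $\tau=\chi(t)\in[0,T_2]$ as time variable. Its derivative is given by $b(\tau):=dt/d\tau=e^{\nu_1t}=1+O(\nu^{2/3})$.

With $n=2\ell+1$, define
\[
\varphi(\zeta)=\frac{\zeta^ne^{-\zeta}}{n!}\one_{\zeta>0},\qquad\check\varphi(v)=\frac1{2\pi(1-iv)^{n+1}},\qquad p(v)=\frac1{(9+v^2)^{\ell+1}} .
\]
Then $\varphi$ is the Fourier transform of $\check\varphi$, $\int\varphi=1$ and $|\check\varphi|\ls p$. The transform of $p$ and its first $\ell$ derivatives are $O(e^{-5|\zeta|/2})$. Let $c_m=\exp(-\theta m^{2/5})$. Our datum is $M+h_{in}=f^b_{in}+u_{in}$, where
\begin{align*}
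f^b_{in}&=M+C_3\eps\Big(p-M\int p\Big)-2\eps\sum_{m\ge1}c_m\operatorname{Re}\big(e^{-imx}\check\varphi(v)\big),\\
u_{in}&=2a\operatorname{Re}\big(e^{ik_0x+i\eta_0v}\check\varphi(v)\big),
\end{align*}
and the amplitude $a\in(0,\eps]$ will be chosen at the end. For $C_3$ large and $\eps$ small, this datum is nonnegative. Since $w(r)\le Wr^{1/3}$, we have $\|f^b_{in}-M\|_w\ls\eps$.

Let $f^b$ be the solution of $\partial_tf+v\partial_xf=\nu\CC(f)$ with datum $f^b_{in}$. For $m\ge1$, its profile in the mode $\mp m$ is
\begin{equation}\label{bg}
-\eps c_m\,\varphi(\pm\eta)\,S(t,0;\mp m,\eta).
\end{equation}
This vanishes at $\eta=\mp m\tau$. So $f^b$ has constant density, and it solves the nonlinear equation exactly.

Write $M+h=f^b+u$, so that $\rho$ is the density of $u$. Equations~\eqref{volt}--\eqref{H} become
\begin{equation}\label{split}
\rho=\rho^0+\LL\rho+Q .
\end{equation}
Here $\rho^0$ is the term coming from $u_{in}$, $\LL\rho$ is the interaction of the field with $f^b$, and $Q$ is the second term of~\eqref{H} with $g$ replaced by the profile of $u$.

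By reality it is enough to consider $k\ge1$. We set $R_k(y)=\rho_k|_{\tau=y/k}$. A mode $l<k$ does not contribute to $(\LL\rho)_k$, because~\eqref{bg} is then evaluated outside its support. Hence
\[
(\LL\rho)_k\big|_{\tau=y/k}=\int_0^y\DD_k(y,z)R_k(z)\,dz+\sum_{l>k}\int_0^y\KK_{kl}(y,z)R_l(z)\,dz .
\]
With $m=l-k$, $s=z/l$ and $\zeta=y-z$, the off-diagonal kernel is
\begin{equation}\label{K}
\begin{gathered}
\KK_{kl}(y,z)=\eps c_m\,b(s)^2\,\frac{\zeta+ms}{l^2}\,\varphi(\zeta)\,e^{-D}\ \ge0,\\
D=\nu_2\frac yk+\nu_1\int_0^{y/k}b(\tau)^3\big(y-k\tau-(z-l\tau)_+\big)^2d\tau .
\end{gathered}
\end{equation}
The term $D$ collects the damping of the background up to time $s$ and that of the mode $k$ afterwards. The expression which is squared in $D$ lies between $0$ and $\zeta+ms\le y$.

The operator $\DD_k$ is the sum of the convolution by $K_k$, in the variable $t$, and of a term due to the homogeneous part of $f^b-M$. The kernel of the latter is $O(\eps k^{-2}e^{-9\zeta/4})$, and altogether
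\begin{equation}\label{D}
|\DD_k(y,z)|\ls k^{-1}e^{-9(y-z)/4}.
\end{equation}

\subsection{An upper bound for all frequencies}
Set
\[
\Theta(\tau)=2.2\sqrt{\eps\tau}=2.2N\sqrt{\tau/T_1},\qquad\|\rho\|_\tau=\Big(\sum_{k\ne0}k^4\sup_{s\le\tau}|\rho_k(s)|^2\Big)^{1/2}.
\]

\begin{lem}\label{up}
If $\rho=H+\LL\rho$ and $\tau\le T_2$, then
\[
\|\rho\|_\tau\ls T^3\mathcal H,\qquad\text{where}\quad\mathcal H=\sup_{s\le\tau}e^{\Theta(\tau)-\Theta(s)}\|H\|_s .
\]
\end{lem}
\begin{proof}
Let $|R|_k=\int_0^{k\tau}e^{-\Theta(y/k)}|R(y)|\,dy$. In the variable $t$, this is an $L^1$ norm with a nonincreasing weight. By Lemma~\ref{res} and the smallness of $\eps$, the operator $(1-\DD_k)^{-1}$ has norm at most some $C_4\ge1$ for $|\cdot|_k$. By~\eqref{D}, its norm is at most $1.05$ when $k$ is larger than some constant $k_1$.

On the support of $\KK_{kl}$ we have $y/k\ge sl/k$. Therefore
\[
\Theta(y/k)-\Theta(s)\ge2.2\sqrt{\eps s}\,\big((1-m/l)^{-1/2}-1\big)\ge1.1\,xm,\qquad x:=\sqrt{\eps s}/l .
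\]
For all $x,\lambda>0$,
\begin{equation}\label{sinh}
\sum_{m\ge1}x^2me^{-\lambda xm}=\frac{x^2}{4\sinh^2(\lambda x/2)}\le\frac1{\lambda^2}.
\end{equation}
Since $\int\zeta\varphi=n+1$, it follows that
\[
\sum_{k<l}\int\KK_{kl}(y,z)\,e^{\Theta(s)-\Theta(y/k)}dy\le b(T_2)^2\Big((n+1)\eps+\frac1{1.21}\Big)\le0.9 .
\]
Let $\pi_k=C_4^{\min(k,k_1+1)}$. For $l>k$ we have $\pi_k\|(1-\DD_k)^{-1}\|\le1.05\,\pi_l$. So $(1-\DD)^{-1}\KK$ has norm at most $0.945$ for the norm $\sum_k\pi_k|R_k|_k$. We deduce that
\[
\sum_{k\ge1}\|R_k\|_{L^1(0,k\tau)}\ls e^{\Theta(\tau)}\int_0^\tau e^{-\Theta(s)}\sum_{k\ge1}k|H_k(s)|\,ds\ls T\mathcal H .
\]

It remains to pass to suprema, by inserting this bound twice in the equation. First, $\KK_{kl}\ls c_mT/k$ and~\eqref{D} give $\sum_kk\sup|R_k|\ls T^2\mathcal H$. Second, $\int\KK_{kl}\,dz\ls mc_mT/k^2$ and $\int|\DD_k|\,dz\ls1/k$ give $\|\rho\|_\tau\ls\|H\|_\tau+T\sum_kk\sup|R_k|$.
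\end{proof}

\subsection{A lower bound for the linearized density}
Let $\rho^1$ be the solution of $\rho^1=\rho^0+\LL\rho^1$. It is proportional to $a$ and contains only modes $|k|\le k_0$.

\begin{lem}\label{low}
If $\theta$ is small enough, then $\|\rho^1\|_{T_2}\gtrsim aN^{-2}e^{1.5N}$.
\end{lem}
\begin{proof}
In this proof $R_k$ refers to $\rho^1$, with $N\le k\le k_0$ and $0\le y\le NT_2$. The functions $R_k$ satisfy a closed system in this range.

\emph{Step 1: positivity.} Let $\mathcal P$ be the convex cone of functions $F\ge0$ such that $e^{2y}F(y)$ is nondecreasing. In~\eqref{K} we have $|\partial_yD|\le\nu_2+3\nu_1NT_2^2\le1$. Since $e^\zeta\varphi(\zeta)$ is nondecreasing, $\KK_{kl}(\cdot,z)$ belongs to $\mathcal P$. In the same way, $\mathcal P$ contains the source
\[
R^0_{k_0}(y)=a\,\varphi(y-\eta_0)\exp\Big(-\nu_2\frac y{k_0}-\nu_1\int_0^{y/k_0}b^3(y-k_0\tau)^2d\tau\Big).
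\]
The source $R_k^0$ vanishes for the other positive $k$. For $F\in\mathcal P$, \eqref{D} gives $\int|\DD_k(y,z)|F(z)\,dz\le CN^{-1}F(y)$. Summing the Neumann series, we get $(1-\DD_k)^{-1}F\ge0.99F$. By downward induction on $k$,
\[
R_k\ge0.99\Big(R_k^0+\sum_{l>k}\KK_{kl}R_l\Big)\ge0 .
\]

\emph{Step 2: a recursion.} Fix $L$ such that $\int_0^L\varphi\ge0.96$. Set
\[
J_k=[\eta_0,\eta_0+L(k_0+1-k)],\qquad r_k=\int_{J_k}R_k\,dy .
\]
Since $N/T_1\to0$ as $\nu\to0$, we have $J_k\subset[\eta_0,1.01\eta_0]$. Let $z\in J_l$, $0\le\zeta\le L$ and $1\le m\le l/2$. Then $y\in J_{l-m}$ and $s\ge T_1/N\ge L$. Using $\nu_1\eta_0^3\le\theta^3N^3$, we find
\[
D\le2\theta+\nu_1b(T_2)^3\,\frac yk\,(2ms)^2\le2\theta+9\theta^3m^2(N/l)^3 .
\]
As $\eps\eta_0=N^3$, Step~1 yields
\begin{equation}\label{rec}
\begin{gathered}
r_k\ge\sum_{k<l\le\min(2k,k_0)}B_{kl}\,r_l,\\ B_{kl}=0.95\,m\,(N/l)^3\exp\big(-\theta m^{2/5}-2\theta-9\theta^3m^2(N/l)^3\big).
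\end{gathered}
\end{equation}
It also yields $r_{k_0}\ge0.95\,a\exp(-2\theta-\theta^3N)$.

\emph{Step 3: the descent by long jumps.} Start from $l=k_0$. As long as $l>102N$, jump from $l$ to $l-m$, where
\[
m=\lceil\theta^{-1}x^{9/5}\rceil,\qquad x=l/N\le N .
\]
For large $N$ we have $m/l\le2\theta^{-1}N^{-1/5}\le1/200$. The process therefore stops at some $l_*\in(101N,102N]$. The cost of a jump is
\[
-\log B_{l-m,l}\le2x^{18/25}+36\theta x^{3/5}+3\log x+2\le C_5x^{18/25},
\]
with an absolute constant $C_5$. The number of jumps starting from $x\in[2^i,2^{i+1})$ is at most $1+\theta N2^{-4i/5}\le2\theta N2^{-4i/5}$. Since $18/25<4/5$, the total cost is at most $C_6\theta N$, with $C_6$ absolute. Thus $r_{l_*}\ge ae^{-0.1N}$ if $\theta$ is small and $N$ is large.

\emph{Step 4: growth.} For $N\le k\le102N$, put $x_k=(N/k)^{3/2}\in[102^{-3/2},1]$. By the identity in~\eqref{sinh},
\[
\sum_{m\ge1}x_k^2\,m\,e^{-0.9x_km}\ge\frac1{4\sinh^2(0.45)}>1.15 .
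\]
There is thus an absolute integer $m_0$ such that the sum over $m\le m_0$ exceeds $1.12$ for all these $k$. If $\theta$ is small enough and $N$ is large, then $B_{k,k+m}\ge0.9\,x_k^2m$ for $m\le m_0$. This fixes $\theta$.

The function $\Psi(k)=1.8N(N/k)^{1/2}$ is convex, so $\Psi(k)-\Psi(k+m)\le0.9x_km$. Since $0.9\times1.12>1$, we obtain
\[
\sum_{m=1}^{m_0}B_{k,k+m}\,e^{\Psi(k+m)}\ge e^{\Psi(k)} .
\]
One jump from $l_*$ gives $r_k\ge10^{-7}r_{l_*}$ for $l_*-m_0\le k<l_*$. By~\eqref{rec} and downward induction,
\[
r_k\ge10^{-7}r_{l_*}\,e^{\Psi(k)-\Psi(100N)}\qquad\text{for }N\le k<l_* .
\]
As $\Psi(N)-\Psi(100N)=1.62N$, this gives $r_N\ge ae^{1.5N}$. Finally, $J_N$ has length at most $LN^2$ and corresponds to times $\tau\le T_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{inst}}
The exponent $1.5N$ in Lemma~\ref{low} exceeds half of the exponent $\Theta(T_2)\le2.22N$ in Lemma~\ref{up}. This is what allows us to control a quadratic error. We measure $u$ in the norm
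\[
[u]^2=\sum_{i+j\le3}T^{-2j}\|\la v\ra\partial_x^i\partial_v^ju\|_{L^2}^2 .
\]

\begin{proof}[Choice of the time and of the amplitude]
Let $Y(\tau)=\|\rho^1\|_\tau+[u_{in}]$. We have $[u_{in}]\ls aN^6\le aT^3$ and $\|\rho^0\|_{T_2}\ls aN^4\le aT^2$. Lemma~\ref{up} therefore gives
\begin{equation}\label{Yup}
Y(\tau)\ls aT^5e^{\Theta(\tau)} .
\end{equation}
Let $\tau_*$ maximize $Y(\tau)e^{-0.6\Theta(\tau)}$ on $[0,T_2]$. We can choose it independently of $a$. Comparing with $\tau=T_2$ and using Lemma~\ref{low}, we get $Y(\tau_*)\ge ae^{0.16N}$. We fix $a$ by requiring $Y(\tau_*)=\beta:=T^{-7.4}$. Then
\begin{equation}\label{Ybar}
a\le\beta e^{-0.16N},\qquad Y(\tau)\le\bar Y(\tau):=\beta e^{-0.6(\Theta(\tau_*)-\Theta(\tau))}\quad\text{for }\tau\le\tau_* .
\end{equation}
In particular $a\le\beta\le1/T\le\eps$, as required for positivity.

By~\eqref{w} and~\eqref{star}, $w(2NT)\le(2N/N_*)^{1/3}N_*\le2\Gamma^{-2/3}N$. Since $\log r\le w(r)$,
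\[
\|u_{in}\|_w\ls a\,e^{(\sigma+1)w(2NT)}\le\beta\le\eps
\]
if $\Gamma$ is large. Hence $\|h_{in}\|_w\ls\eps$, which is at most a constant times $\eps_*$ once $\Gamma$ is fixed.

Next, $\Theta(T_1/400)=0.11N$ and $N\ge\Gamma\log T$. For large $\Gamma$, \eqref{Yup} and~\eqref{Ybar} thus give $Y(T_1/400)\le\beta/2$. It follows that $\tau_*>T_1/400$ and
\begin{equation}\label{late}
\sum_{0<|k|\le k_0}k^4\sup_{T_1/400\le\tau\le\tau_*}|\rho^1_k(\tau)|^2\ge\beta^2/4 .\qedhere
\end{equation}
\end{proof}

\begin{proof}[Control of the nonlinear terms]
The function $u$ solves
\[
\partial_tu+v\partial_xu+E\partial_vu+E\partial_vf^b=\nu\CC(u).
\]
We estimate $\frac d{dt}[u]^2$. Thanks to the factors $T^{-j}$, the commutators with $v\partial_x$ contribute at most $CT^{-1}[u]^2$. Either collision operator contributes at most $C\nu[u]^2\le CT^{-1}[u]^2$. The same computation at order four, applied to $f^b$, shows that $[\partial_vf^b]\ls T$ for $t\le T$.

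In $E\partial_vu$, we integrate by parts when no derivative falls on $E$. In the other terms we use $H^1(\T)\subset L^\infty(\T)$ and $\|E\|_{H^3}\ls\|\rho\|_{H^2}$. This gives
\[
\frac d{dt}[u]\ls T^{-1}[u]+T\|\rho\|_{H^2}(1+[u]).
\]
Hence, as long as $T^2\|\rho\|_\tau\le1$,
\begin{equation}\label{u}
\sup_{s\le\tau}[u(s)]\ls[u_{in}]+T^2\|\rho\|_\tau .
\end{equation}

To estimate $Q$, we use $\chi(t-s)S_k(t-s)\le T$ in~\eqref{H}, and we bound $\sup_\xi|\widehat u(m,\xi)|$ by the $L^2(\la v\ra^2dv)$ norm of the $m$-th Fourier coefficient of $u$. Since the space $\ell^2$ with weight $\la k\ra^3$ is a convolution algebra,
\begin{equation}\label{Q}
\|Q\|_\tau\ls T\int_0^\tau\|\rho(s)\|_{H^2}[u(s)]\,ds\ls T^2\|\rho\|_\tau\sup_{s\le\tau}[u(s)] .
\end{equation}

By~\eqref{split}, the difference $\rho^2=\rho-\rho^1$ solves $\rho^2=Q+\LL\rho^2$. Lemma~\ref{up} and the first inequality in~\eqref{Q} show that $\|\rho^2\|_\tau$ is finite, hence continuous in $\tau$, as long as the solution exists. It vanishes at $\tau=0$.

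Suppose that $\|\rho^2\|_s\le\bar Y(s)$ for all $s\le\tau$, where $\tau\le\tau_*$. Then~\eqref{Ybar}, \eqref{u} and~\eqref{Q} give $\|Q\|_s\ls T^4\bar Y(s)^2$. Since $2\times0.6>1$, the function $e^{-\Theta}\bar Y^2$ is increasing, and Lemma~\ref{up} yields
\[
\|\rho^2\|_\tau\ls T^7\bar Y(\tau)^2\le T^{-0.4}\,\bar Y(\tau).
\]
By continuity and~\eqref{u}, the solution exists up to $\tau_*$ and $\|\rho^2\|_{\tau_*}\ls T^{-0.4}\beta$.

Thus~\eqref{late} holds for $\rho$, with $\beta^2/16$ on the right. For some $k\ne0$ and some $\tau\in[T_1/400,\tau_*]$, we therefore have
\[
|\rho_k(\tau)|\gtrsim\beta k_0^{-5/2}\ge T^{-9.9}.
\]
For small $\nu$ this gives $|\rho_k|\ge T^{-10}$, at a time $t\in[\theta T/400,T]$. The proofs of Theorems~\ref{inst} and~\ref{main} are complete.
\end{proof}

\end{document}
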